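\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
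\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\title[Controllability of critical waves]{Global controllability of
energy-critical wave equations from spacetime regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing quintic wave equation on a closed three-dimensional
manifold or in a bounded domain of $\R^3$, with a control acting in an open
spacetime region.

We prove that the Geometric Control Condition (GCC) implies exact
controllability between arbitrary states of finite energy, in the same time as
for the linear equation. Conversely, exact controllability forces every ray to
meet the closure of the region. Without GCC, we prove approximate
controllability in the energy space from every nonempty open subset of the
manifold, in a time independent of the data.

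The proofs use random superpositions of Gaussian beams. Their self-interaction
acts as a force outside the control region, and their fluctuations are
negligible in the critical Strichartz norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact three-dimensional Riemannian manifold, let $T>0$, and let
$G$ be a relatively open subset of $(0,T)\times M$. Write
$\Box=\partial_t^2-\Delta$ and $u[t]=(u(t),\partial_tu(t))$. This paper concerns
the controlled equation
\begin{equation}\label{eq:main}
\Box u+f(u)=h\chi_G,\qquad u|_{\partial M}=0,\qquad
u[0]=y_0\in\cH:=H^1_0(M)\times L^2(M),
\end{equation}
where $f$ is a real polynomial of degree five with leading coefficient $\mu\ne0$.
The main case is $f(u)=u^5$, the defocusing energy-critical equation. We say that
\eqref{eq:main} is {\it globally exactly controllable} if for all
$y_0,y_1\in\cH$ there is $h\in L^2(G)$ such that $u[T]=y_1$. It is {\it globally
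approximately controllable} if, for every $y_0$, the states $u[T]$ so obtained
are dense in $\cH$. In both definitions $G$ and $T$ are fixed before the data are
chosen.

\subsection{Background and setting}

\subsubsection{Linear waves}
For $f=0$ and $G=(0,T)\times\omega$, exact controllability holds under the
geometric control condition of Bardos--Lebeau--Rauch \cite{BLR}. Le
Rousseau--Lebeau--Terpolilli--Tr\'elat \cite{LLTT} extended this to open
spacetime regions. In rougher situations rays alone do not decide the question.
Niu--Wang--Xiang \cite{NWX} found that, for measurable spacetime sets on the
circle, a conserved quantity can obstruct controllability under GCC, and they
identified the symmetry condition which has to be added. Liao--L\"u--Zhang
\cite{LLZ} showed that a smooth time-dependent potential can destroy
controllability from an open cylinder satisfying GCC. The linearization of
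\eqref{eq:main} contains a time-dependent potential, so one may ask whether the
nonlinear problem also needs a second condition.

\subsubsection{Semilinear waves}
Exact controllability in a fixed time is known, under suitable geometric
assumptions, when $f$ grows like $u$ times a small power of $\log|u|$; see
\cite{Zua,FYZ} and the problem list \cite{ZZ}. For defocusing subcritical powers,
Dehman--Lebeau--Zuazua \cite{DLZ} and Joly--Laurent \cite{JL13,JL14} combine
stabilization with local control, which gives a time depending on the size of
the data. Dehman--Lebeau \cite{DL} reach the linear time for data whose low
frequencies are small.

At the critical power the nonlinearity is no longer a compact perturbation.
Dehman--G\'erard \cite{DG} proved stabilization on $\R^3$ with damping outside a
ball. On closed manifolds, Laurent \cite{Lau} proved stabilization and
controllability for data which are small in a weaker norm, under a condition
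slightly stronger than GCC. To our knowledge, large-data controllability of the
quintic equation under GCC was open even if the time is allowed to depend on the
data.

\subsubsection{Solutions and rays}
Throughout, $M$ is smooth and connected. It is either a closed manifold, in which
case $H^1_0=H^1$, or the closure of a bounded domain of $\R^3$ whose boundary has
no contact of infinite order with a line. Put $Q=[0,T]\times M$ and
\[
Z=L^1_tL^2_x,\qquad X=L^5_tL^{10}_x,\qquad
Y=C_tH^1_0\cap C^1_tL^2\cap L^4_tL^{12}_x .
\]
For $V\subset Q$, the spaces $Z(V)$ and $L^2(V)$ consist of functions vanishing
outside $V$. The Strichartz estimates (see \cite{BSS} for the boundary case) give
\begin{equation}\label{eq:strichartz}
\|u\|_X\le C\|u\|_Y\le C\big(\|u[0]\|_\cH+\|\Box u\|_Z\big).
\end{equation}
By H\"older's inequality, $f:X\to Z$ is Lipschitz on bounded sets. Solutions are
always understood to lie in $Y$, where they are unique. For $f(u)=u^5$ and $h=0$
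they exist globally for all data in $\cH$; see \cite{Kap} for closed manifolds
and \cite{BLP} for domains.

A {\it ray} is a unit speed generalized geodesic $\gamma$, identified with the
curve $t\mapsto(t,\gamma(t))$. Rays form a continuous flow on the unit tangent
bundle, in which a vector at the boundary is identified with its reflection
\cite{MS}. A ray is {\it regular} if it meets $\partial M$ only transversally, and
only finitely often in bounded time. Almost every ray is regular, and the flow
preserves the Liouville measure \cite[Chapter 6]{CFS}.

\begin{enumerate}[leftmargin=4.5em]
\item[({\bf GCC})] Every ray meets $G$ at some time in $(0,T)$.
\end{enumerate}

\subsection{Pump waves}\label{sec:int-pump}
The mechanism is easiest to see in flat space. Take $p_0\in C_c^\infty(0,1)$ with
$\int p_0^5=1$ and a large number $A$. Let $p$ be the $1$-periodic function equal
to $Ap_0(A^5s)$ on $[0,1]$, and put
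\[
W_\lambda=b(x_1-t)\,p\big(\lambda(x_1-t)\big).
\]
This is a free wave. The mean of $p^k$ is $O(A^{k-5})$, so for a fixed $v$,
\[
(v+W_\lambda)^5\rightharpoonup v^5+b(x_1-t)^5+O(A^{-1})(1+|v|^4)
\qquad\text{as }\lambda\to\infty .
\]
If $W_\lambda$ is created in $G$ and later absorbed in $G$, then $v$ feels a force
along the rays in between, where no control acts. We call such a wave a
{\it pump}.

Three difficulties remain. The force is spread along whole rays and must be
localized. Plane waves do not survive caustics and reflections. Finally, the
oscillating part of $(v+W_\lambda)^5$ produces a wave of large energy, which at
the critical power must not concentrate. We treat the first by using each force
to modulate the next pump, and the other two by building pumps from many
independent random Gaussian beams.

Several ideas are borrowed. Large auxiliary solutions which start and end at rest
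come from Coron's return method \cite{Cor}. The successive enlargement of a space
of forces is modelled on Agrachev--Sarychev \cite{AS}; see also \cite{Shi}. Using
the mean of a fast oscillation as a force is familiar from convex integration
\cite{DS}, and the gain of integrability by randomization from \cite{BT}.
Weighted ray integrals produced by interacting Gaussian beams appear in inverse
problems \cite{FO}.

\subsection{The null-convex hull}\label{sec:int-hull}
The following set describes where pumps can exert a force.

\begin{definition}
For an open spacetime set $V$, let $V^+$ be the union of all ray segments with both
endpoints in $V$. Put $G_0=G$ and $G_{k+1}=G_k^+$. The {\it null-convex hull} of
$G$ is $\widehat G=\bigcup_kG_k$.
\end{definition}

By continuity of the flow these sets are open. Every ray segment with both
endpoints in $\widehat G$ lies in $\widehat G$. We shall use a
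{\it separation condition}.

\begin{enumerate}[leftmargin=4.5em]
\item[({\bf SC})] $Q\setminus\widehat G$ is the union of two disjoint closed sets
$Q_-\supset\{0\}\times M$ and $Q_+\supset\{T\}\times M$.
\end{enumerate}

Let $D(G)$ be the set of $(t,x)\in Q$ for which there are $(t_\pm,x_\pm)\in G$ with
\[
d(x,x_-)<t-t_-,\qquad d(x,x_+)<t_+-t .
\]
Thus $D(G)$ is the intersection of the future and the past of $G$.

\begin{proposition}[Geometry of the hull]\label{prop:hull}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item If $G$ satisfies {\rm(GCC)}, then it satisfies {\rm(SC)}, and $\widehat G=D(G)$.
\item For every nonempty open $\omega\subset M$ there is $T_\omega<\infty$ such that
$(0,T)\times\omega$ satisfies {\rm(SC)} for all $T\ge T_\omega$.
\end{enumerate}
\end{proposition}

\subsection{Approximate controllability}\label{sec:int-approx}
Our first theorem does not require (GCC), and its proof uses no unique
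continuation theorem.

\begin{theorem}\label{thm:approx}
Let $f(u)=u^5$. If $G$ satisfies {\rm(SC)}, then \eqref{eq:main} is globally
approximately controllable. In particular, this holds for $G=(0,T)\times\omega$,
where $\omega$ is any nonempty open set and $T\ge T_\omega$.
\end{theorem}

\subsection{Exact controllability}\label{sec:int-exact}
The main result is the following.

\begin{theorem}\label{thm:exact}
Let $f(u)=u^5$. If $G$ satisfies {\rm(GCC)}, then \eqref{eq:main} is globally
exactly controllable. Conversely, if \eqref{eq:main} is globally exactly
controllable, then every ray meets $\overline G$.
\end{theorem}

For a cylinder, any two states of finite energy can therefore be joined in any
time larger than the geometric control time of $\omega$. This is false in any
time smaller than the geometric control time of $\overline\omega$.

The sufficiency follows from a statement which needs no sign condition.

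\begin{theorem}\label{thm:transfer}
Let $f$ be any real polynomial of degree five, and let $G$ satisfy {\rm(GCC)}.
Suppose that $v\in Y$ and $\Box v+f(v)\in Z(D(G))$. Then there are $h\in L^2(G)$
and a solution $u$ of \eqref{eq:main} with $u[0]=v[0]$ and $u[T]=v[T]$.
\end{theorem}

So, even for the focusing equation, controls in $G$ join the same pairs of states
as arbitrary forces in $D(G)$.

\begin{remark}
The proofs give no useful bound on the cost of the control. We do not claim that
$T_\omega$ is optimal, and we do not treat control regions which are only
measurable.
\end{remark}

\noindent{\it Organization of the paper.} Sections \ref{sec:pump}--\ref{sec:exact}
develop Sections \ref{sec:int-pump}--\ref{sec:int-exact} in the same order.
Appendix \ref{app:beam} constructs the beams, and Appendix \ref{app:aux} proves
four auxiliary lemmas.

\section{Pump waves}\label{sec:pump}

For $F\in Z$, let $\cU F\in Y$ solve $\Box w=F$, $w[0]=0$, and put
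$\cE F=(\cU F)[T]$. Let $\cD$ be the space of smooth real functions on $Q$ which
vanish on $\partial M$ and near $t=0$ and $t=T$.

\subsection{Generated forces}

\begin{definition}\label{def:pump}
Let $\cS\subset Z$ be a closed subspace. A function $\sigma\in L^\infty(Q)$ is
{\it generated} by $\cS$ if for every $\eps>0$ there are random functions
$W_n\in\cD$ and deterministic functions $m_1,\dots,m_5\in L^\infty(Q)$ with the
following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\|m_k\|_\infty\le\eps$ for $k\le4$, and $\|m_5-\sigma\|_\infty\le\eps$.
\item $\sup_n\E\|W_n\|_{L^q(Q)}^q<\infty$ for every $q<\infty$, and
$\dist_Z(\Box W_n,\cS)\to0$ uniformly in the random parameter.
\item For every bounded linear $\cT:L^2(Q)\to Y$, every $b\in L^\infty(Q)$ and
$1\le k\le5$,
\[
\big\|\cT\big(b(W_n^k-m_k)\big)\big\|_X\to0\quad\text{in probability}.
\]
\item For every $\eta>0$ there is a bounded linear $H:L^2(Q)\to\cS$ such that, for
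all $b\in L^\infty(Q)$ and $1\le k\le5$,
\[
\limsup_n\E\big\|\cE(I+H)\big(b(W_n^k-m_k)\big)\big\|_\cH^2\le\eta\|b\|_\infty^2 .
\]
\end{enumerate}
We call $\cS$ {\it saturated} if it is closed and contains every function which it
generates.
\end{definition}

Given $\eps$ and a corresponding pump, set $m_0=1$ and define, for $s\in\R$, the
averaged nonlinearity
\[
f_\eps(u;s)=\sum_{k=0}^5\frac{s^k}{k!}f^{(k)}(u)\,m_k .
\]
By (P1),
\begin{equation}\label{eq:average}
f_\eps(u;s)=f(u)+\mu s^5\sigma+\sum_{k=0}^4c_ku^k,\qquad \|c_k\|_\infty\le C\eps,
\end{equation}
uniformly for bounded $s$. By Taylor's formula,
\begin{equation}\label{eq:fluct}
f(u+sW_n)-f_\eps(u;s)=\sum_{k=1}^5\frac{s^k}{k!}f^{(k)}(u)\,(W_n^k-m_k).
\end{equation}

\subsection{Driven Gaussian beams}
A {\it ray bundle} is a set $[t_0,t_1]\times\cO$, where $\cO$ is an open set of unit
tangent vectors at interior points, with the following property. For
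$\rho\in\cO$, the ray $\gamma_\rho$ issued from $\rho$ at time $t_0$ is regular on
$[t_0,t_1]$, ends at an interior point, and has a number of reflections
independent of $\rho$. Every regular segment with interior endpoints belongs to
a ray bundle.

The reflection times are smooth in $\rho$ and cut the bundle into finitely many
pieces. A function $\psi(t,\rho)$ is {\it piecewise smooth} if on each piece it is
the restriction of a smooth function. We extend it by zero outside the bundle and
put
\[
\cP\psi(t,x)=\int_{S_xM}\psi\big(t,\rho(t,x,v)\big)\dd v ,
\]
where $\rho(t,x,v)$ is the value at time $t_0$ of the flow line through $(x,v)$ at
time $t$. Invariance of the Liouville measure $\mathrm d\rho$ shows that $\cP$ is
bounded from $L^2([t_0,t_1]\times\cO)$ to $L^2(Q)$. For $\lambda\ge1$ let
\[
e_\rho(t,x)=\big(1+\lambda\,d(x,\gamma_\rho(t))^2\big)^{-2}\chi_{[t_0,t_1]}(t).
\]

The next lemma says that a force carried by rays can modulate the amplitude of a
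beam. It is proved in Appendix \ref{app:beam}.

\begin{lemma}[Driven beams]\label{lem:beam}
On a ray bundle there are piecewise smooth functions $a\ne0$ (complex) and
$\kappa>0$, piecewise smooth positive definite quadratic forms $q_{t,\rho}$ on
$T_{\gamma_\rho(t)}M$, and complex phases $\varphi_\rho$, with the following
property. Let $\alpha(t,\rho)$ be complex, continuous and piecewise smooth, let
$\cO'\subset\cO$ be compact, and let $\delta>0$. For $\rho\in\cO'$ and
$\lambda\ge1$ there is a smooth function $U=U^\alpha_{\rho,\lambda}$ on
$[t_0,t_1]\times M$, continuous in $\rho$, zero on $\partial M$ and supported within
distance $\delta$ of $\gamma_\rho$, such that, uniformly in $\rho$:
\begin{enumerate}[label={\rm(B\arabic*)}]
\item $|U|\le Ce_\rho$.
\item If $\gamma_\rho(t)$ stays away from $\partial M$ and
$x=\exp_{\gamma_\rho(t)}(\lambda^{-1/2}y)$ with $y$ bounded, then as
$\lambda\to\infty$,
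\[
U(t,x)=(\alpha a)(t,\rho)\,e^{i\lambda\varphi_\rho(t,x)}+o(1),\qquad
\lambda\Im\varphi_\rho(t,x)=q_{t,\rho}(y)+o(1).
\]
\item For some complex $g_{\rho,\lambda}\in C_c^\infty(\cO)$,
\[
\Box U=\cP\big(g_{\rho,\lambda}\,\kappa^{-1}a\,\partial_t\alpha\big)
+O_{L^\infty}(\lambda^{-2}).
\]
\item If $\alpha=1$, then $\|\partial_tU(t_1)\|_{L^2}\ge c\lambda^{1/4}$ for large
$\lambda$.
\end{enumerate}
\end{lemma}

We write $J(t,\rho)=\int e^{-q_{t,\rho}(y)}\dd y>0$.

\subsection{Random superposition}
We need two linear facts, both proved in Appendix \ref{app:aux}. The first is a
Sobolev inequality for systems of functions, due to Lieb \cite{Lieb} and Rumin
\cite{Rum}.

\begin{lemma}\label{lem:square}
Suppose that $u_1,\dots,u_n\in H^1_0(M)$ satisfy
$\|\sum_jc_ju_j\|_{H^1}\le s|c|$ for all $c\in\R^n$. Then
\[
\int_M\Big(\sum_j|u_j|^2\Big)^3\le Cs^4\sum_j\|u_j\|_{H^1}^2 .
\]
\end{lemma}

\begin{lemma}[Forces in thin tubes]\label{lem:tube}
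Suppose that the rays of a bundle start in an open set $V\subset Q$. Let
$\cO'\subset\cO$ be compact and $\eta>0$. There are $\delta>0$ and a bounded linear
$H:L^2(Q)\to L^2(V)$ such that
\[
\|\cE(I+H)F\|_\cH\le\eta\|F\|_{L^2}
\]
whenever $F$ is supported in
$\{t_0\le t\le t_1,\ d(x,\gamma_\rho(t))\le\delta\}$ for some $\rho\in\cO'$.
\end{lemma}

Given $\cS$ and a ray bundle, call a complex piecewise smooth function $\psi$
{\it available} if the real and imaginary parts of $\cP(g\psi)$ belong to $\cS$ for
every complex $g\in C_c^\infty(\cO)$. Available functions form a complex vector
space.

\begin{proposition}\label{prop:pump}
Let $\cS$ be saturated, and let $V\subset(0,T)\times M$ be open with
$Z(V)\subset\cS$. Consider a ray bundle whose rays start and end in $V$. Let
$\alpha$ be continuous and piecewise smooth. If $\kappa^{-1}a\,\partial_t\alpha$ is
available, then so is $J|a|^4a\,\overline\alpha$.
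\end{proposition}

\begin{proof}
Fix a probability density $g\in C_c^\infty(\cO)$ and put $\cO'=\supp g$. Choose
$\zeta\in C_c^\infty(t_0,t_1)$ and $\delta>0$ so that, at times in $[t_0,t_1]$ where
$\zeta$ is not locally equal to $1$, the $\delta$-neighborhoods of the rays
$\gamma_\rho$, $\rho\in\cO'$, lie in $V$. Let $(\rho_j,\theta_j)$ be independent with
law $g\dd\rho\otimes\mathrm d\theta/2\pi$. For $A\ge1$, define $\lambda$ by
$n=A^{-5}\lambda^{3/2}$ and put
\[
W_n=A\sum_{j=1}^nB_j,\qquad
B_j=\zeta(t)\Re\big(e^{i\theta_j}U^1_{\rho_j,\lambda}
+e^{2i\theta_j}U^\alpha_{\rho_j,2\lambda}\big).
\]
We verify Definition \ref{def:pump}, with $A$ large and fixed and $n\to\infty$.

\smallskip
{\it Step 1. Property {\rm(P2)}.} The terms of $\Box B_j$ created by $\zeta$ are
supported in $V$. By (B3) and the assumption,
$\dist_Z(\Box W_n,\cS)\le CAn\lambda^{-2}\to0$.

The random point $\gamma_{\rho_j}(t)$ has a bounded density. Hence
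\begin{equation}\label{eq:envelope}
\E\,e_{\rho_j}(t,x)\le C\lambda^{-3/2},\qquad
\|e_\rho\|_{L^2(Q)}\le C\lambda^{-3/4}.
\end{equation}
Let $(\rho_j',\theta_j')$ be an independent copy of the sample. Put
$e_j=e_{\rho_j}+e_{\rho_j'}$ and $\Lambda=1+\sum_{j\le n}e_j$. At each point,
$\Lambda$ is a sum of independent nonnegative bounded variables with bounded
total mean. All its moments are therefore bounded uniformly in $(t,x)$ and $n$.
Since $|W_n|\le CA\Lambda$, (P2) follows.

\smallskip
{\it Step 2. Property {\rm(P1)}.} Fix $(t,x)$ with $x\notin\partial M$. In the
integral defining $\E B_1^k(t,x)$, use the position and the direction of the ray
at time $t$ as variables, and rescale the position by $\lambda^{1/2}$ around $x$.
The average over $\theta$ removes $\Re\varphi_\rho$. By (B1), (B2) and dominated
convergence,
\[
\lambda^{3/2}\,\E B_1^k\to\sigma_k:=\zeta^k\,\cP(g\psi_k)
\]
almost everywhere and boundedly, where
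\[
\psi_k=\int\!\!\int_0^{2\pi}
\Big(\Re\big(ae^{i\theta-q(y)}+\alpha ae^{2i\theta-2q(y)}\big)\Big)^k
\frac{\mathrm d\theta}{2\pi}\dd y .
\]
Expanding the fifth power gives
\begin{equation}\label{eq:psi5}
\psi_5=\psi_5[\alpha]=J|a|^4\Re(\alpha\overline a)\,\big(C_1+C_2|\alpha|^2\big),
\qquad C_1=\tfrac54\,6^{-3/2},\quad C_2=\tfrac{15}8\,8^{-3/2}.
\end{equation}
By independence, $\E W_n^k$ converges almost everywhere and boundedly to
\[
m_k=\sum_\pi\prod_{I\in\pi}A^{|I|-5}\sigma_{|I|},
\]
where $\pi$ runs over the partitions of $\{1,\dots,k\}$. The $\sigma_k$ are bounded
and do not depend on $A$. So (P1) holds with $\sigma=\sigma_5$ when $A$ is large.

\smallskip
{\it Step 3. Property {\rm(P3)}.} We may assume $\|b\|_\infty\le1$. Since
$\E W_n^k\to m_k$ in $L^2(Q)$, it suffices, here and in Step 4, to consider
$\xi=b(W_n^k-\E W_n^k)$. Let $D_j$ be the change in $\xi$ when $(\rho_j,\theta_j)$ is
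replaced by $(\rho_j',\theta_j')$. Then $|D_j|\le C\Lambda^4e_j$, where from now on
$C$ depends on $A$. Put $\Xi=\|\Lambda^9\|_{L^2(Q)}$; all moments of $\Xi$ are
bounded in $n$. By Cauchy--Schwarz and \eqref{eq:envelope},
\begin{equation}\label{eq:Dj}
\sum_j\|D_j\|_{L^2}^2\le C\Xi,\qquad
\Big\|\sum_jc_jD_j\Big\|_{L^2}^2\le C\sum_jc_j^2\int_Q\Lambda^9e_j
\le C\Xi\lambda^{-3/4}|c|^2 .
\end{equation}
Let $\Sigma=(\sum_j|\cT D_j|^2)^{1/2}$. Lemma \ref{lem:square}, applied at each time,
and Minkowski's inequality give
\[
\|\Sigma\|_{L^\infty L^6}^6\le C\Xi^3\lambda^{-3/2},\qquad
\|\Sigma\|_{L^4L^{12}}^2\le C\Xi .
\]
Consequently
\[
\|\Sigma\|_{L^8(Q)}^8\le\|\Sigma\|_{L^\infty L^6}^4\|\Sigma\|_{L^4L^{12}}^4
\le C\Xi^4\lambda^{-1}.
\]

We use the moment form of the Efron--Stein inequality \cite{BBLM}. If $R$ is a
function of independent variables and $R_j$ is obtained by resampling the $j$-th
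one, then $\E|R-\E R|^8\le C\,\E(\sum_j|R-R_j|^2)^4$. Apply it to
$R=(\cT\xi)(t,x)$, which has mean zero, and integrate over $Q$:
\[
\E\|\cT\xi\|_{L^8(Q)}^8\le C\,\E\|\Sigma\|_{L^8(Q)}^8\le C\lambda^{-1}.
\]
Since $\|w\|_X\le\|w\|_{L^8(Q)}^{2/5}\|w\|_{L^4L^{12}}^{3/5}$ and
$\E\|\cT\xi\|_Y^2\le C$, we obtain (P3).

\smallskip
{\it Step 4. Property {\rm(P4)}.} Apply Lemma \ref{lem:tube} with a parameter
$\eta'$, obtaining $H$ and a radius $\delta'$. Split $D_j$ into three disjointly
supported parts: one in the $\delta'$-tube of $\gamma_{\rho_j}$, one in that of
$\gamma_{\rho_j'}$, and one outside both. The last part is bounded by
$C\Lambda^4(\lambda\delta'^2)^{-2}$. The usual Efron--Stein inequality, applied to
the coordinates in $\cH$, and \eqref{eq:Dj} give
\[
\E\|\cE(I+H)\xi\|_\cH^2\le\sum_j\E\|\cE(I+H)D_j\|_\cH^2
\le C\eta'^2+C_{\eta'}n\lambda^{-4}.
\]
This proves (P4).

\smallskip
{\it Step 5. Conclusion.} Since $\cS$ is saturated, $\sigma_5\in\cS$. The difference
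$\cP(g\psi_5)-\sigma_5$ lies in $Z(V)$, and $g$ was an arbitrary smooth probability
density. Hence $\psi_5[\alpha]$ is available. The same holds with $\alpha$ replaced
by any complex multiple. By \eqref{eq:psi5},
\[
8\psi_5[\alpha]-\psi_5[2\alpha]=6C_1J|a|^4\Re(\alpha\overline a).
\]
Using this for $\alpha$ and $i\alpha$, we see that the real and imaginary parts of
$J|a|^4a\overline\alpha$ are available.
\end{proof}

\section{The null-convex hull}\label{sec:hull}

\subsection{Pumps generate all forces in the hull}

\begin{proposition}\label{prop:saturation}
A saturated subspace $\cS$ which contains $L^2(G)$ contains $Z(\widehat G)$.
\end{proposition}

\begin{proof}
Since $\cS$ is closed, it contains $Z(G)$. It suffices to show that
$Z(V)\subset\cS$ implies $Z(V^+)\subset\cS$ for open $V\subset(0,T)\times M$.

Take a ray bundle whose rays start and end in $V$, and put
\[
K(t,\rho)=\int_{t_0}^t\big(\kappa J|a|^4\big)(s,\rho)\dd s .
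\]
This function is real, continuous, piecewise smooth and strictly increasing in
$t$. We claim that $J|a|^4aK^m$ is available for every integer $m\ge0$. For $m=0$,
apply Proposition \ref{prop:pump} with $\alpha=1$. If the claim holds for $m$, then
\[
\kappa^{-1}a\,\partial_tK^{m+1}=(m+1)J|a|^4aK^m
\]
is available, and Proposition \ref{prop:pump} with $\alpha=K^{m+1}$ gives the claim
for $m+1$.

The functions $gJ|a|^4aK^m$, with $g\in C_c^\infty(\cO)$, span a dense subspace of
$L^2([t_0,t_1]\times\cO)$. Indeed, if $\psi$ is orthogonal to them, then
$\int\overline\psi J|a|^4aK^m\dd t=0$ for almost every $\rho$ and all $m$. The
Weierstrass theorem gives $\psi=0$. Hence $\cP\psi\in\cS$ for every real
$\psi\in L^2$. Taking $\psi(t,\rho)=F(t,\gamma_\rho(t))$, we get $F\,\cP1\in\cS$ for
every bounded $F$. Now $\cP1>0$ on the open set $E$ of interior points swept by the
bundle at times in $(t_0,t_1)$. Therefore $Z(E)\subset\cS$.

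At an interior point of $V^+$, the directions whose rays meet $V$ both earlier and
later form a nonempty open set. At almost every point, almost every direction is
regular. So the sets $E$ cover almost all of $V^+$, and countably many of them
already do. This gives $Z(V^+)\subset\cS$.
\end{proof}

We shall use this through the following principle.

\begin{lemma}\label{lem:zorn}
Let $\mathfrak F$ be a family of linear subspaces of $Z$ containing $L^2(G)$, with
$L^2(G)\in\mathfrak F$. Suppose that:
\begin{enumerate}[label={\rm(\alph*)}]
\item the union of a chain in $\mathfrak F$ belongs to $\mathfrak F$;
\item if $\cS\in\mathfrak F$, then $\overline\cS\in\mathfrak F$;
\item if $\cS\in\mathfrak F$ is closed and generates $\sigma$, then
$\cS+\R\sigma\in\mathfrak F$.
\end{enumerate}
Then some member of $\mathfrak F$ contains $Z(\widehat G)$.
\end{lemma}

\begin{proof}
By (a) and Zorn's lemma, $\mathfrak F$ has a maximal element. It is saturated by (b)
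and (c), so Proposition \ref{prop:saturation} applies.
\end{proof}

\subsection{GCC implies SC}

\begin{proof}[Proof of Proposition \ref{prop:hull}{\rm(i)}]
Let $p\in Q\setminus\widehat G$. Each ray through $p$ meets $G$ either before $p$ or
after $p$, and not both. Both alternatives are open conditions on the ray. The
rays through $p$ are parametrized by a sphere or a closed hemisphere, which is
connected. So either all of them meet $G$ after $p$, or all of them meet $G$
before $p$. Put $p$ in $Q_-$ in the first case and in $Q_+$ in the second. These two
sets are relatively open in the compact set $Q\setminus\widehat G$ and partition
it, hence they are closed. They contain the initial and the final slice,
respectively. This is (SC).

The set $D(G)$ contains $G$. By the triangle inequality it contains every ray
segment with endpoints in $D(G)$. Thus $\widehat G\subset D(G)$.

For the converse, let $p\in Q_-$ and let $p'\in Q$ be an earlier point on a ray
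through $p$. This ray meets $G$ after $p$. So $p'\notin\widehat G$, since otherwise
$p\in\widehat G$; therefore $p'\in Q_-$. Suppose now that $p=(t,x)$ lies in $D(G)$,
and take $(t_-,x_-)\in G$ with $d(x,x_-)<t-t_-$. We can join $x_-$ to $x$ by finitely
many ray segments of total length exactly $t-t_-$, going back and forth if
necessary. Following this path backward gives $(t_-,x_-)\in Q_-$, which is absurd.
So $Q_-$ is disjoint from $D(G)$, and by symmetry so is $Q_+$.
\end{proof}

\subsection{Long cylinders satisfy SC}

\begin{proof}[Proof of Proposition \ref{prop:hull}{\rm(ii)}]
The hull of $\R\times\omega$ in $\R\times M$ has the form $\R\times O$. The open set
$O$ contains every ray segment with endpoints in $O$. By Poincar\'e recurrence,
almost every ray starting in $O$ returns to $O$ at arbitrarily large times, and so
never leaves $O$. By continuity, every ray starting in $O$ stays in $\overline O$.

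Let $x\in\overline O$ be an interior point of $M$, and let $B$ be a small convex
ball centered at $x$. Since $B$ meets $O$, we have $B\subset\overline O$. Thus
$O\cap B$ and its image under the geodesic symmetry at $x$ are open and dense in
$B$, so they intersect. Hence $x$ lies on a segment with endpoints in $O$, and
$x\in O$. By connectedness, $O$ contains the interior of $M$. Using reflected rays,
$O=M$.

The hulls of $(-k,k)\times\omega$ are open and increase to $\R\times M$. By
compactness, one of them contains $\{0\}\times M$. Therefore, for large $T$, the hull
of $(0,T)\times\omega$ contains $\{T/2\}\times M$. This implies (SC).
\end{proof}

\subsection{A reference trajectory}
Under (SC), fix $\chi\in C^\infty(Q)$ equal to $1$ near $Q_-$ and to $0$ near $Q_+$.

\begin{lemma}\label{lem:reference}
Let $f(u)=u^5$ and assume {\rm(SC)}. For all $y_0,y_1\in\cH$ there is $v\in Y$ with
$v[0]=y_0$, $v[T]=y_1$ and $\Box v+v^5\in Z(\widehat G)$.
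\end{lemma}

\begin{proof}
Let $v_0,v_1$ be the unforced solutions with $v_0[0]=y_0$ and $v_1[T]=y_1$. Take
$v=\chi v_0+(1-\chi)v_1$.
\end{proof}

\section{Approximate controllability}\label{sec:approx}

\subsection{Replacing a force by a pump}
We use the standard stability property below; see Appendix \ref{app:aux}. Its
constants depend on the norm in $X$ and not on the energy.

\begin{lemma}\label{lem:stability}
For every $R$ there are $\delta_0,C>0$ with the following property. Let $v\in Y$
satisfy $\Box v\in Z$ and $\|v\|_X\le R$. Let $P(u)=e+\sum_{k\le4}c_ku^k$ with
$\|e\|_Z,\|c_k\|_\infty\le\delta\le\delta_0$. Then there is $u\in Y$ such that
\[
\Box u+f(u)+P(u)=\Box v+f(v),\qquad u[0]=v[0],\qquad\|u-v\|_Y\le C\delta .
\]
\end{lemma}

Fix $y_0\in\cH$. For a subspace $\cS\subset Z$, let
\[
\cR(\cS)=\{u[T]:\ u\in Y,\ u[0]=y_0,\ \Box u+f(u)\in\cS\}.
\]

\begin{proposition}\label{prop:approx}
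For every open $G$ and every real polynomial $f$ of degree five,
$\cR(Z(\widehat G))$ is contained in the closure of $\cR(L^2(G))$ in $\cH$.
\end{proposition}

\begin{proof}
Let $\mathfrak F$ consist of the subspaces $\cS\supset L^2(G)$ with
$\cR(\cS)\subset\overline{\cR(L^2(G))}$. Condition (a) of Lemma \ref{lem:zorn} is
clear, and (b) follows from Lemma \ref{lem:stability}. For (c), suppose that $\cS$
is closed and generates $\sigma$, and that
\[
\Box v+f(v)=S+c\sigma,\qquad S\in\cS,\qquad v[0]=y_0 .
\]
We must show that $v[T]\in\overline{\cR(\cS)}$. Define $s\in\R$ by $\mu s^5=-c$, and
take a pump with a small $\eps$. By \eqref{eq:average} and Lemma
\ref{lem:stability}, there is $v_\eps$ with
\[
\Box v_\eps+f_\eps(v_\eps;s)=S,\qquad v_\eps[0]=y_0,\qquad\|v_\eps-v\|_Y\le C\eps .
\]
It suffices to prove $v_\eps[T]\in\overline{\cR(\cS)}$.

By (P2), there is $R$ such that $\|W_n\|_X\le R$ with probability at least $3/4$.
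Let $\delta>0$. On the right of \eqref{eq:fluct}, replace $u=v_\eps$ by a bounded
function close to it in $X$. We obtain $b_k\in L^\infty(Q)$ such that, whenever
$\|W_n\|_X\le R$,
\[
\|f(v_\eps+sW_n)-f_\eps(v_\eps;s)-\xi_n\|_Z\le\delta,\qquad
\xi_n:=\sum_{k=1}^5b_k(W_n^k-m_k).
\]
By (P4), we can choose $H$ so that, for large $n$,
$\|\cE(I+H)\xi_n\|_\cH\le\delta$ with probability at least $3/4$. By (P3), the
function $r_n=-\cU(I+H)\xi_n$ tends to $0$ in $X$ in probability. So, for large $n$
and a suitable realization, $\widetilde u=v_\eps+sW_n+r_n$ satisfies
\[
\big\|\Box\widetilde u+f(\widetilde u)-(S+s\Box W_n-H\xi_n)\big\|_Z\le2\delta,\qquad
\widetilde u[0]=y_0,\qquad\|\widetilde u[T]-v_\eps[T]\|_\cH\le\delta .
\]
By (P2), we may also assume that $\Box\widetilde u+f(\widetilde u)$ is within
$3\delta$ of $\cS$. Moreover, $\|\widetilde u\|_X\le\|v_\eps\|_X+|s|R+1$, a bound
independent of $\delta$. Lemma \ref{lem:stability} now gives a point of $\cR(\cS)$
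within $C_\eps\delta$ of $v_\eps[T]$. Letting $\delta\to0$ proves (c), and Lemma
\ref{lem:zorn} concludes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}
Combine Lemma \ref{lem:reference} with Propositions \ref{prop:approx} and
\ref{prop:hull}(ii).

\section{Exact controllability}\label{sec:exact}

\subsection{Controllability implies GCC for the closure}

\begin{proposition}\label{prop:necessary}
If every state of $\cH$ can be reached from $y_0=0$, then every ray meets
$\overline G$.
\end{proposition}

\begin{proof}
Otherwise some regular ray with interior endpoints avoids $\overline G$ on $[0,T]$.
Let $\psi_\lambda=\lambda^{-1/4}U^1_{\rho,\lambda}$ be a beam along it, supported
away from $G$. By (B1) and (B3),
$\|\psi_\lambda\|_{L^\infty L^{10}}\le C\lambda^{-2/5}$ and
$\Box\psi_\lambda=O(\lambda^{-2})$. For $y=(y^0,y^1)\in\cH$ put
\[
\ell_\lambda(y)=\int_M\nabla y^0\cdot\nabla\psi_\lambda(T)+y^1\,\partial_t\psi_\lambda(T).
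\]
If $y=u[T]$ is reached from $0$, the energy identity and an integration by parts
in time give
\[
\ell_\lambda(y)=\int_Q\partial_tu\,\Box\psi_\lambda
+\int_Qf'(u)\,\partial_tu\,\psi_\lambda-\Big[\int_Mf(u)\psi_\lambda\Big]_{t=0}^{t=T}.
\]
Here $f'(u)\partial_tu\in L^{5/4}L^{10/9}$ and $f(u)\in C_tL^{6/5}$. Thus
$\lambda^{2/5}\ell_\lambda(y)$ is bounded for every $y\in\cH$. This contradicts the
uniform boundedness principle, because $\|\ell_\lambda\|\ge c$ by (B4).
\end{proof}

For the rest of this section, assume (GCC) and fix $v\in Y$ with
\[
S_0:=\Box v+f(v)\in Z(\widehat G).
\]

\subsection{Linear control and compactness}
The following is a consequence of \cite{LLTT}; see Appendix \ref{app:aux}.

\begin{lemma}\label{lem:linear}
There is a bounded linear $\cG:Z\to Y$ such that $w=\cG F$ satisfies
\[
\Box w-F\in L^2(G),\qquad w[0]=w[T]=0 .
\]
Moreover, $\cG F=\cU F$ whenever $\cE F=0$.
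\end{lemma}

The next lemma shows that only the pure fifth power fails to be compact.

\begin{lemma}\label{lem:product}
Let $z_n$ be bounded in $X$ and tend to $0$ in $L^1(Q)$. Let $W_n$ be bounded in
$L^{18}(Q)$, and let $u_1,\dots,u_i\in X$. If $1\le j\le4$ and $i+l+j\le5$, then
$u_1\cdots u_i\,W_n^l\,z_n^j\to0$ in $Z$.
\end{lemma}

\begin{proof}
All factors are bounded in $X$. By H\"older's inequality and density, we may assume
that $u_1,\dots,u_i$ are bounded. By interpolation, $z_n\to0$ in $L^{9/2}L^9$. The
claim follows from H\"older's inequality, since $2j/9+l/18\le1$ and
$j/9+l/18\le1/2$.
\end{proof}

Bounded sets of $Y$ are relatively compact in $L^1(Q)$. Hence $Lw=f'(v)w$ defines a
compact operator $Y\to Z$. The linearized equation need not be controllable from
$G$, but finitely many forces in $\widehat G$ repair this.

\begin{lemma}\label{lem:fredholm}
There is a bounded operator of finite rank $\Theta:X\to Z(\widehat G)$ such that
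$I+(L-\Theta)\cG$ is invertible on $Z$.
\end{lemma}

\begin{proof}
The operator $I+L\cG$ is Fredholm of index zero. Given $F\in Z$, let $w_0,w_1\in Y$
solve $(\Box+L)w=F$ with $w_0[0]=0$ and $w_1[T]=0$. They exist by
\eqref{eq:strichartz}, applied on short time intervals. With the cutoff $\chi$ given
by (SC), put $w=\chi w_0+(1-\chi)w_1$. Then $w[0]=w[T]=0$, so $\cG\Box w=w$, and
\[
(I+L\cG)\Box w=F+[\Box,\chi](w_0-w_1).
\]
The last term lies in $Z(\widehat G)$. Therefore some
$\sigma_1,\dots,\sigma_m\in Z(\widehat G)$ form a basis of a complement of the range
of $I+L\cG$. The kernel has dimension $m$, and $\cG$ is injective on it. Choose
$\ell_1,\dots,\ell_m\in X^*$ such that the functionals $\ell_i\cG$ separate the
points of the kernel, and put $\Theta w=\sum_i\ell_i(w)\sigma_i$. Then
$I+(L-\Theta)\cG$ is injective and has index zero.
\end{proof}

\subsection{Schemes and their index}
Write $f(v+w)-f(v)=Lw+N(w)$, so that $\|N(w)\|_Z\le C\|w\|_X^2$ for $\|w\|_X\le1$.
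By Lemma \ref{lem:fredholm}, we can fix $r>0$ so small that
\begin{equation}\label{eq:r}
32|\mu|\,\|\cG\|_{Z\to X}\,r^4<1
\end{equation}
and such that
\begin{equation}\label{eq:r2}
F=(\Theta-L)\cG F-\tau N(\cG F),\quad0\le\tau\le1
\qquad\Longrightarrow\qquad\|\cG F\|_X\ne r .
\end{equation}
Indeed, a solution with $\|\cG F\|_X=r$ would satisfy $r\le C\|F\|_Z\le Cr^2$.

Let $B=\{w\in X:\|w\|_X\le r\}$. Let $\mathcal C$ be the convex set of bounded
continuous maps $\Psi:B\to Z$ such that $w\mapsto\Psi(w)+\mu w^5$ sends sets bounded
in $Y$ to relatively compact sets. Call $\Psi\in\mathcal C$ {\it admissible} if
$w\ne\cG\Psi(w)$ whenever $\|w\|_X=r$. For $R>\sup_B\|\Psi\|_Z$, put
\[
\Omega_R=\{F\in Z:\ \|\cG F\|_X<r,\ \|F\|_Z<R\}.
\]
By \eqref{eq:r}, on $\overline{\Omega_R}$ the map $\Psi\cG$ is the sum of a compact
map and a map with Lipschitz constant at most $1/2$. It is thus a strict set
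contraction. For such maps there is a degree which extends that of Leray--Schauder
and has the same solution, excision and homotopy properties; see \cite{Nus} and
\cite[\S9]{Dei}. For admissible $\Psi$ we set
\[
\ind\Psi=\deg(I-\Psi\cG,\Omega_R,0),
\]
which does not depend on $R$. We use three facts.
\begin{enumerate}[label=(D\arabic*)]
\item If $\ind\Psi\ne0$, then $w=\cG\Psi(w)$ has a solution in $B$.
\item The index is constant along a segment of admissible maps.
\item If $\Psi$ is admissible, every $\Psi'\in\mathcal C$ uniformly close enough to
$\Psi$ is admissible and has the same index. This holds because $I-\Psi\cG$ is
proper, hence bounded away from $0$ on $\partial\Omega_R$.
\end{enumerate}

\begin{definition}
Let $\cS\subset Z$ be a subspace. An {\it $\cS$-scheme} is a pair of bounded
continuous maps $S,W$ on $B$, with values in finite-dimensional subspaces of $Z$ and
of $\cD$ respectively, such that
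\begin{equation}\label{eq:scheme}
S_0+S(w)+\Box W(w)\in\cS\qquad\text{for all }w\in B,
\end{equation}
and such that
\[
\Psi(w)=S(w)+f(v)-f\big(v+w+W(w)\big)
\]
is admissible with nonzero index.
\end{definition}

A map of this form belongs to $\mathcal C$ by Lemma \ref{lem:product}. If $w$ is
given by (D1), then $u=v+w+W(w)$ has the same initial and final states as $v$, and
\begin{equation}\label{eq:scheme-solution}
\Box u+f(u)\in\cS+L^2(G).
\end{equation}
Our aim is therefore to find an $L^2(G)$-scheme.

\begin{lemma}\label{lem:first}
The pair $(S,W)=(\Theta,0)$ is a $Z(\widehat G)$-scheme.
\end{lemma}

\begin{proof}
Here $\Psi=\Theta-L-N$. The maps $(\Theta-L-\tau N)\cG$, $0\le\tau\le1$, form a
segment of strict set contractions. By \eqref{eq:r2} they have no fixed point on
$\partial\Omega_R$ for large $R$. Hence $\ind\Psi$ is the Leray--Schauder degree of
the invertible operator $I+(L-\Theta)\cG$, which is $\pm1$.
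\end{proof}

\subsection{Pumps preserve the index}

\begin{proposition}\label{prop:remove}
Suppose that a closed subspace $\cS$ generates $\sigma$. If there is an
$(\cS+\R\sigma)$-scheme, then there is an $\cS$-scheme.
\end{proposition}

\begin{proof}
We may assume $\sigma\notin\cS$. Let $(S,W)$ be the given scheme, with associated map
$\Psi$. There is a bounded continuous $c:B\to\R$ such that
$S_0+S+\Box W-c\sigma\in\cS$. Define $s(w)$ by $\mu s(w)^5=-c(w)$.

\smallskip
{\it Step 1. The averaged map.} For a pump with parameter $\eps$, put
\[
\Psi_\eps(w)=S(w)-c(w)\sigma+f(v)-f_\eps\big(v+w+W(w);s(w)\big).
\]
This map belongs to $\mathcal C$, and $\sup_B\|\Psi_\eps-\Psi\|_Z\le C\eps$ by
\eqref{eq:average}. By (D3), we can fix $\eps$ so that $\Psi_\eps$ is admissible with
nonzero index.

\smallskip
{\it Step 2. The new scheme.} Use (P2), and (P3) with $\cT=\cG$ and $b$ in a
countable dense subset of $C(Q)$. By a diagonal argument we find a deterministic
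sequence of realizations, still denoted by $W_n$, which is bounded in $L^{18}(Q)$ and
satisfies $\cG(b(W_n^k-m_k))\to0$ in $X$ for all $b\in C(Q)$. By \eqref{eq:fluct} and
the density of $C(Q)$ in $X$,
\begin{equation}\label{eq:negligible}
\big\|\cG\big(f(u+sW_n)-f_\eps(u;s)\big)\big\|_X\to0
\qquad\text{for all }u\in X,\ s\in\R .
\end{equation}
Choose $E_n\to0$ in $Z$ with $\Box W_n+E_n\in\cS$. The pair
\[
\big(S-c\sigma+sE_n,\ W+sW_n\big)
\]
satisfies \eqref{eq:scheme}. Let $\Psi_n$ be its associated map. By (D2), it remains
to show that, for large $n$, every map $(1-\tau)\Psi_\eps+\tau\Psi_n$ with
$0\le\tau\le1$ is admissible.

\smallskip
{\it Step 3. No concentration.} Suppose not. Along a subsequence we then have
\[
w_n=\cG F_n,\qquad F_n=(1-\tau_n)\Psi_\eps(w_n)+\tau_n\Psi_n(w_n),\qquad\|w_n\|_X=r .
\]
The $F_n$ are bounded in $Z$, so the $w_n$ are bounded in $Y$. Passing to a further
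subsequence, $w_n$ converges to some $w\in B$, in $L^1(Q)$ and weakly in $X$. We may
also assume that the finite-dimensional quantities $S(w_n)$, $W(w_n)$, $c(w_n)$,
$s(w_n)$ converge to $S_*,W_*,c_*,s_*$. Put
\[
z_n=w_n-w,\qquad u=v+w+W_*,\qquad F_*=S_*-c_*\sigma+f(v)-f_\eps(u;s_*).
\]
Lemma \ref{lem:product} gives, in $Z$,
\[
F_n=F_*-\mu z_n^5-\tau_n\big(f(u+s_*W_n)-f_\eps(u;s_*)\big)+o(1).
\]
Apply $\cG$ and use \eqref{eq:negligible}. With $z_*=\cG F_*-w$, we obtain
\[
z_n-z_*=-\mu\,\cG(z_n^5)+o(1)\quad\text{in }X.
\]
Since $z_n\rightharpoonup0$, we have $\|z_*\|_X\le\liminf\|z_n-z_*\|_X$. Hence the
number $\beta=\limsup\|z_n\|_X\le2r$ satisfies
\[
\beta\le2\limsup\|z_n-z_*\|_X\le2|\mu|\,\|\cG\|_{Z\to X}\,\beta^5 .
\]
By \eqref{eq:r}, $\beta=0$, and then $z_*=0$. Thus $w_n\to w$ in $X$ and
$\|w\|_X=r$. By continuity of $S$, $W$ and $c$, we have $F_*=\Psi_\eps(w)$. So
$w=\cG\Psi_\eps(w)$, which contradicts the admissibility of $\Psi_\eps$.
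\end{proof}

\subsection{Proof of Theorems \ref{thm:transfer} and \ref{thm:exact}}
Let $\mathfrak F$ consist of the subspaces $\cS\supset L^2(G)$ for which the existence
of an $\cS$-scheme implies that of an $L^2(G)$-scheme. We check the conditions of
Lemma \ref{lem:zorn}.

The functions in \eqref{eq:scheme} span a finite-dimensional space. This gives (a).
For (b), move each vector of a basis of that space slightly so that it lies in
$\cS$, and add the resulting uniformly small correction to $S$. By (D3), we obtain an
$\cS$-scheme. Condition (c) is Proposition \ref{prop:remove}.

Lemmas \ref{lem:zorn} and \ref{lem:first} now give an $L^2(G)$-scheme. By
\eqref{eq:scheme-solution}, a control in $L^2(G)$ joins $v[0]$ to $v[T]$. Since
$\widehat G=D(G)$ by Proposition \ref{prop:hull}(i), Theorem \ref{thm:transfer}
follows. Together with Lemma \ref{lem:reference} and Proposition
\ref{prop:necessary}, it gives Theorem \ref{thm:exact}. \qed

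\appendix

\section{Proof of Lemma \ref{lem:beam}}\label{app:beam}

Fix $\rho_0=(x_0,v_0)\in\cO$ and write $\gamma=\gamma_{\rho_0}$. The reflections divide
$\gamma$ into legs, each of which we prolong slightly as a geodesic of the ambient
space. A function is {\it flat} if it vanishes to infinite order on the leg under
consideration. The phases and amplitudes below come from differential equations for
Taylor coefficients and Borel's lemma. They depend smoothly on $\rho_0$, so all
estimates are locally uniform in $\rho_0$. The bracket $\langle\cdot,\cdot\rangle$ is
the complex bilinear extension of the metric.

\smallskip
{\it Step 1. The classical construction.} We recall the facts we need about reflected
Gaussian beams; see \cite{Ral} and \cite[Chapter 2]{KKL}. Near each leg there is a
smooth phase $\varphi(t,x)$ such that
$(\partial_t\varphi)^2-\langle\nabla\varphi,\nabla\varphi\rangle$ is flat, and
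\[
\varphi=0,\quad\partial_t\varphi=-1,\quad\nabla\varphi=\dot\gamma
\quad\text{on the leg},\qquad
\Im\varphi(t,x)\ge c\,d(x,\gamma(t))^2 .
\]
On the first leg we prescribe
$\varphi(t_0,\exp_{x_0}y)=\langle v_0,y\rangle+\frac i2|y|^2$. The restrictions to
$\R\times\partial M$ of two consecutive phases agree to infinite order at the
reflection point. We let $q$ be the quadratic part of $\Im\varphi(t,\cdot)$ at
$\gamma(t)$. Up to a flat multiple of $\lambda^2e^{i\lambda\varphi}$,
\[
\Box(e^{i\lambda\varphi}b)=e^{i\lambda\varphi}(i\lambda\mathcal Lb+\Box b),\qquad
\mathcal L=2\partial_t\varphi\,\partial_t-2\langle\nabla\varphi,\nabla\rangle+\Box\varphi .
\]
On the leg, $\mathcal L=-2\frac{\mathrm d}{\mathrm dt}+\Box\varphi$. Equations
$\mathcal Lb=b'$ can be solved modulo flat functions, with data given on $\{t=t_0\}$ or
on $\R\times\partial M$. We define $a$ on $\gamma$ by $2\dot a=(\Box\varphi)a$ and
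$a(t_0)=1$, with a change of sign at each reflection.

\smallskip
{\it Step 2. A phase which is constant along rays.} Put
$\nu=-\nabla\varphi/\partial_t\varphi$. Modulo flat functions, the eikonal equation
and its gradient give
\[
\langle\nu,\nu\rangle=1,\qquad\partial_t\nu+\nabla_\nu\nu=0 .
\]
For a unit vector $(x,v)$ near $\rho_0$, define
\[
\Gamma(x,v)=\varphi(t_0,x)+\tfrac i4\langle v-\nu(t_0,x),v-\nu(t_0,x)\rangle .
\]
Transport it by the flow: $\Phi(t,x,v)=\Gamma(\rho(t,x,v))$. This defines a smooth
function near the lift $(t,\gamma(t),\dot\gamma(t))$ of each prolonged leg. Work modulo
functions vanishing to infinite order on the lift, and let $\mathcal I$ be the ideal
generated by the components of $v-\nu$. We claim that
\begin{equation}\label{eq:ideal}
\Phi-\varphi\in\mathcal I^2 .
\end{equation}

This is true at $t=t_0$. Let $\mathcal X$ be the sum of $\partial_t$ and the geodesic
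vector field, acting covariantly on vectors. Then $\mathcal X\Phi=0$, while
\[
\mathcal X(v-\nu)=-\nabla_{v-\nu}\nu,\qquad
\mathcal X\varphi=\partial_t\varphi\,(1-\langle v,\nu\rangle)
=\tfrac12\partial_t\varphi\,\langle v-\nu,v-\nu\rangle .
\]
By the first equation, along the flow $v-\nu$ equals a smooth invertible matrix
applied to its initial value. Integrating the second equation gives \eqref{eq:ideal}
on the first leg. At a reflection, the two phases have the same tangential
derivatives, hence opposite normal derivatives, to infinite order. So $v$ and $\nu$ are
reflected by the same linear map, and $\Phi-\varphi$ is unchanged. The argument
therefore continues on the following legs.

\smallskip
{\it Step 3. The Hessian in the direction variable.} Use normal coordinates $y$ at
$x_0$, and write $v=v_0+\eta+O(|y|^2+|\eta|^2)$ with $\eta\perp v_0$. Let $y^\perp$ be
the component of $y$ orthogonal to $v_0$. Then
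$\nu(t_0,\cdot)=v_0+iy^\perp+O(|y|^2)$, and up to cubic terms
\[
\Gamma=v_0\cdot y+\tfrac12\eta\cdot y
+i\big(\tfrac12|y|^2-\tfrac14|y^\perp|^2+\tfrac14|\eta|^2\big).
\]
Thus $\Im\Gamma$ has a nondegenerate minimum $0$ at $\rho_0$. If
$\vartheta=\langle v,\mathrm dx\rangle$ is the contact form, then up to quadratic terms
\[
\mathrm d\Re\Gamma-\vartheta=\tfrac12(y\cdot\mathrm d\eta-\eta\cdot\mathrm dy).
\]
This form vanishes at $\rho_0$, and its linearization there is antisymmetric. The
reflected flow preserves $\vartheta$. So $\mathrm d\Re\Phi(t,\cdot)-\vartheta$ has the
same two properties at $(\gamma(t),\dot\gamma(t))$. Restrict it to the sphere
$S_{\gamma(t)}M$, on which $\vartheta=0$. The Hessian of $\Re\Phi$ on this sphere is
then both symmetric and antisymmetric, so it vanishes. Consequently $\dot\gamma(t)$ is
a critical point of $\Phi(t,\gamma(t),\cdot)$, with Hessian $i\mathsf H$ where
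$\mathsf H$ is real and positive definite. Put
\[
\kappa=2\pi(\det\mathsf H)^{-1/2}>0 .
\]

\smallskip
{\it Step 4. Stationary phase.} Let $\zeta_0\in C_c^\infty(\cO)$ have small support and
equal $1$ near $\rho_0$, and let $\psi$ be piecewise smooth. Away from the lifted ray,
the integrand defining $\cP(\zeta_0e^{i\lambda\Gamma}\psi)$ is exponentially small.
Near a reflection point the integral splits into an incoming and an outgoing part. By
transversality, each part is the restriction to $M$ of the integral associated with
one prolonged leg.

Apply the stationary phase theorem for complex phases with parameters
\cite[Theorem 7.7.12]{Hor} to each part. It gives a complete expansion in powers of
$\lambda$, with smooth coefficients, multiplied by $e^{i\lambda\Phi^0(t,x)}$. On the
leg, the Taylor series of $\Phi^0$ is the formal critical value of $\Phi$ with respect
to $v$. By \eqref{eq:ideal} and Step 3, the formal critical point is $v=\nu$ and the
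critical value is $\varphi$. So $\Phi^0-\varphi$ is flat. A flat function times
$e^{i\lambda\varphi}$ is $O(\lambda^{-\infty})$, and we may replace $\Phi^0$ by
$\varphi$. Hence, for every $N$,
\begin{equation}\label{eq:stationary}
\lambda\,\cP(\zeta_0e^{i\lambda\Gamma}\psi)
=\sum_{\rm legs}e^{i\lambda\varphi}\sum_{l=0}^N\lambda^{-l}b_l
+O_{L^\infty}(\lambda^{-N-1}),
\qquad b_0=\kappa\,\psi(\cdot,\rho_0)\ \text{ on }\gamma ,
\end{equation}
with smooth $b_l$ supported near the legs.

\smallskip
{\it Step 5. The driven beam.} Take $\psi=-2i\kappa^{-1}a\,\partial_t\alpha$ and $N=2$.
Leg after leg, solve
\[
i\mathcal La_l+\Box a_{l-1}=b_l,\qquad 0\le l\le2,\qquad a_{-1}=0,
\]
modulo flat functions. At $t_0$ prescribe $a_0=\alpha(t_0,\rho_0)$ and $a_1=a_2=0$. At
a reflection, prescribe the outgoing amplitudes on the boundary to be the negatives of
the incoming ones. On $\gamma$ the first equation reads
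$i\mathcal La_0=-2ia\,\partial_t\alpha$. Since $\alpha$ is continuous, its solution is
$a_0=\alpha a$.

Let $U$ be the sum over the legs of $e^{i\lambda\varphi}\sum_l\lambda^{-l}a_l$, each
term cut off to a small neighborhood of its leg. Its boundary trace is
$O(\lambda^{-\infty})$ with all derivatives. We subtract an equally small extension of
this trace, supported near the reflection points. By \eqref{eq:stationary}, (B3) holds
with $g_{\rho_0,\lambda}=-2i\lambda^2\zeta_0e^{i\lambda\Gamma}$. For $x\in M$,
transversality shows that the distance from $x$ to a prolonged leg at time $t$ is at
least a constant times its distance to the reflected ray. This gives (B1). Properties
(B2) and (B4) follow from the leading term. \qed

\section{Auxiliary lemmas}\label{app:aux}

\subsection{Proof of Lemma \ref{lem:square}}
We follow Rumin's argument. Let $\Pi_e$ be the spectral projector of $1-\Delta$ on
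$[0,e]$. Agmon's inequality $\|u\|_\infty^2\le C\|u\|_{H^1}\|u\|_{H^2}$ gives
$\|\Pi_eu\|_\infty\le Ce^{1/4}\|u\|_{H^1}$. By the assumption,
$(\sum_j|\Pi_eu_j(x)|^2)^{1/2}\le Cse^{1/4}$. With $\Sigma=(\sum_j|u_j|^2)^{1/2}$, we get
\begin{align*}
\sum_j\|u_j\|_{H^1}^2&=\int_M\int_0^\infty\sum_j|(I-\Pi_e)u_j|^2\dd e\dd x\\
&\ge\int_M\int_0^\infty(\Sigma-Cse^{1/4})_+^2\dd e\dd x=cs^{-4}\int_M\Sigma^6 .
\end{align*}
This is the stated inequality. \qed

\subsection{Proof of Lemma \ref{lem:tube}}
Regard $\cE$ as an operator $L^2(Q)\to\cH$, and let $\cE_V$ be its restriction to
$L^2(V)$. For $y\in\cH$, the function $\phi=\cE^*y$ is a free Dirichlet wave, of norm at
most $C\|y\|$ in $C_tL^2\cap C_t^1H^{-1}$, and $\cE_V^*y=\chi_V\phi$. For $\delta>0$ put
$H=-\cE_V^*(\cE_V\cE_V^*+\delta^2)^{-1}\cE$. Then
\[
\big(\cE(I+H)\big)^*y=\cE^*y_\delta,\qquad
y_\delta=\delta^2(\cE_V\cE_V^*+\delta^2)^{-1}y,
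\]
where $\|y_\delta\|\le\|y\|$ and $\|\cE_V^*y_\delta\|\le\delta\|y\|$.

If the lemma fails for every $\delta$, there are $\delta_n\to0$, $\rho_n\to\rho\in\cO'$
and a bounded sequence of free waves $\phi_n$ with the following properties:
$\phi_n\to0$ in $L^2(V)$, and the $L^2$ norm of $\phi_n$ in the $\delta_n$-tube of
$\gamma_{\rho_n}$ is at least $\eta$. After extracting a subsequence and subtracting the
weak limit, we may assume $\phi_n\rightharpoonup0$, with the lower bound $\eta/2$.

Let $\mathsf m$ be a microlocal defect measure of $(\phi_n)$. In the interior,
$\mathsf m$ is carried by the characteristic set and is invariant under the
bicharacteristic flow. Its support also propagates through transversal reflections;
see \cite{Ger,Leb,BG}. Short time intervals around the reflection times and the
endpoints carry little mass, because $\phi_n$ is bounded in $L^\infty L^2$. So
$\mathsf m$ charges the set of covectors based at interior points of $\gamma_\rho$.
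Those whose ray is not tangent to $\gamma_\rho$ form a set which meets each
bicharacteristic in a countable set. This set is $\mathsf m$-null by invariance and
Fubini's theorem. The remaining covectors lie on the two lifts of $\gamma_\rho$. These
lifts pass over $V$, so they are outside $\supp\mathsf m$. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:stability}}
The difference $w=u-v$ must solve $\Box w=f(v)-f(v+w)-P(v+w)$ with $w[0]=0$. Divide
$[0,T]$ into $C(R)$ intervals, on each of which the $L^5L^{10}$ norm of $1+|v|$ is
smaller than a constant depending only on $f$ and \eqref{eq:strichartz}. On each
interval, the Duhamel map is a contraction on a small ball of $L^5L^{10}$. The norm of
$w$ in $Y$ on this interval is at most a constant times the sum of $\delta$ and the norm
in $\cH$ of its initial data. If $\delta_0$ is small enough, we can iterate over all the
intervals. \qed

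\subsection{Proof of Lemma \ref{lem:linear}}
By compactness of the set of rays, some open $G'\Subset G$ satisfies (GCC), in a time
smaller than $T$. By \cite[Theorem 1.8$'$]{LLTT},
\begin{equation}\label{eq:obs}
\|\phi[0]\|_{L^2\times H^{-1}}\le C\|\phi\|_{L^2(G')}
\end{equation}
for every free Dirichlet wave if $\partial M\ne\emptyset$, and for every free wave with
zero spatial mean if $M$ is closed.

In the closed case these waves have codimension two, so the restriction map
$\phi\mapsto\phi|_G$ has closed range. It is also injective. Indeed, if $\phi=0$ on $G$,
then for small $\tau$ the wave $\phi(t+\tau)-2\phi(t)+\phi(t-\tau)$ has zero mean and
vanishes on $G'$. By \eqref{eq:obs} it is zero. Thus $\partial_t^2\phi=\Delta\phi=0$, so
$\phi$ is an affine function of $t$ alone, and it must vanish.

In both cases, therefore, $\cE_G^*$ is bounded below and $\cE_G\cE_G^*$ is invertible.
The operator
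\[
\cG=\cU\big(I-\cE_G^*(\cE_G\cE_G^*)^{-1}\cE\big)
\]
has the required properties by \eqref{eq:strichartz}. \qed

\end{document}
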